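\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\norm}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\height}{\mathrm{h}}
\newcommand{\gerp}{\mathfrak{p}}
\newcommand{\gerq}{\mathfrak{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\logast}{log^\ast\!}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A nearly quadratic Stewart theorem\\ on prime factors of linear recurrences}
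\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for every large~$n$, the largest prime factor of $a^n-b^n$, or of the $n$th term of a Lucas sequence, is at least $c\,\ph(n)^2/\log n$. This is within one logarithm of a conjecture made by Stewart in 1977. The result is explicit, and has a version for algebraic numbers of any degree. It follows from the estimate $\nu_p(\gamma^n-1)\ll \height(\gamma)\log n$, with a constant independent of~$p$.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
\label{sintro}

Throughout, $\gamma$ is a non-zero algebraic number which is not a root of unity. We write $K=\Q(\gamma)$, and we let $d$ and $D_K$ be the degree and the discriminant of~$K$. A prime $\gerp$ of~$K$ is a \textit{primitive divisor} of $\gamma^n-1$ if $\gamma$ is a $\gerp$-adic unit whose order modulo~$\gerp$ is exactly~$n$.

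Our starting point is the theorem with which Stewart~\cite{St13} settled problems of Erd\H os and Schinzel.

\begin{theorem}[Stewart]
\label{thstew}
Suppose that $\gamma$ is rational, or quadratic of norm $\pm1$. If $n\ge n_0$, then $\nu_\gerp(\gamma^n-1)\ge1$ for some prime $\gerp$ of~$K$ lying above a rational prime
$$
p\ge n\exp\left(c\frac{\log n}{\log\log n}\right).
$$
\end{theorem}

Stewart has $c=1/104$, with $n_0$ depending on~$\gamma$. Bilu, Gun and Hong~\cite{BGH} made the theorem explicit and uniform. They obtained $c=0.0005$ and $n_0=\exp(10^6)$ in the rational case, and $c=0.0002$ and $n_0=\exp\exp(\max\{10^9,3|D_K|\})$ in the quadratic case. Hong~\cite{Ho22} removed the condition on the norm. The case $d\ge3$, even with $\norm\gerp$ in place of~$p$, is posed as an open problem in \cite[Remark~9.1]{BGH}.

These bounds are all of the shape $n^{1+o(1)}$, and much more is expected. Stewart \cite[page~430]{St77} conjectured that the cyclotomic factor $\Phi_n(a,b)$ of $a^n-b^n$ has a prime divisor $p\gg\ph(n)^2$. Murty and Wong~\cite{MW02} deduced $p\gg n^{2-\varepsilon}$ from the $abc$ conjecture. Murty and S\'eguin~\cite{MS19} obtained $p\gg\ph(n)^2$ for $b=1$, assuming that $\nu_p(a^{p-1}-1)$ is bounded. Very recently Jaswal~\cite{Ja26} proved unconditionally that $p\ge n^{3/2-\varepsilon}$ for \textit{almost all}~$n$.

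In this article we reach the exponent $2-o(1)$ for \textit{all} large~$n$, without any hypothesis and in every degree.

\begin{theorem}
\label{thrat}
Let $\gamma$ be rational. For every $n\ge e^{100}$, the number $\gamma^n-1$ has a primitive divisor
$$
p\ge \frac{\ph(n)^2}{2\cdot10^5\log n}.
$$
\end{theorem}

\begin{theorem}
\label{thquad}
Let $\gamma$ be quadratic of norm $\pm1$. For every $n\ge e^{200}|D_K|^{10}$, the number $\gamma^n-1$ has a primitive divisor lying above a rational prime
$$
p\ge \frac{\ph(n)^2}{3\cdot10^7\,|D_K|^{1/2}\log|D_K|\,\log n}.
$$
\end{theorem}

Applied to $\gamma=\alpha/\beta$, these two theorems bound from below the largest prime factor of the Lucas number $(\alpha^n-\beta^n)/(\alpha-\beta)$. To state the result in arbitrary degree, put $\logast x=\max\{\log x,1\}$ and
$$
C_K=250\cdot 64^d\,|D_K|^{1/2}\logast|D_K|.
$$
As usual, $\omega(n)$ is the number of distinct prime factors of~$n$.

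\begin{theorem}
\label{thgen}
Let $d\ge2$ and $n\ge\exp(d^{10})|D_K|^{10}$. Then $\gamma^n-1$ has a primitive divisor $\gerp$ with
\begin{equation}
\label{enorm}
\norm\gerp\ge\frac{\ph(n)^2}{24C_K\log n}.
\end{equation}
It also has a primitive divisor lying above a rational prime
\begin{equation}
\label{eunder}
p\ge\frac{\ph(n)^2}{24C_K\,d^{\omega(n)+1}\log n}.
\end{equation}
\end{theorem}

For a fixed field both right-hand sides are $n^{2-o(1)}$. In particular, this solves the problem from~\cite{BGH} mentioned above.

As in \cite{St13,BGH}, everything rests on an upper bound for $\nu_\gerp(\gamma^n-1)$. There it is derived from Yu's theorem~\cite{Yu13} on $p$-adic logarithmic forms, and for $\gamma\in\Q$ it has the shape $p^{1-o(1)}\height(\gamma)\logast n$. We remove the dependence on the prime altogether.

\begin{theorem}
\label{thord}
For every prime $\gerp$ of~$K$ and every positive integer~$n$,
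$$
\nu_\gerp(\gamma^n-1)\le C_K\,\height(\gamma)\logast n .
$$
\end{theorem}

\begin{remark}
\begin{enumerate}
\item
The order of magnitude in Theorem~\ref{thord} is optimal in each of $\height(\gamma)$ and~$n$ separately. To see this, take $p=2$ and $(\gamma,n)=(2^k+1,1)$ or $(3,2^k)$. On the other hand, $C_K$ involves the discriminant, whereas \cite[Theorem~1.4]{BGH} depends on the field only through its degree.

\item
Let $a>b\ge1$ be coprime integers. Theorem~\ref{thord} and the inequality $a^n-b^n\ge a^{n-1}$ give at once
$$
\nu_p(a^{p-1}-b^{p-1})\le16000\log a\,\logast p,\qquad
\sum_{p\mid a^n-b^n}\log p\ge\frac{n-1}{16000\logast n}.
$$

\item
We do not prove Stewart's conjecture: Theorem~\ref{thrat} misses it by a factor $\log n$. Remark~\ref{rlog} shows where this factor is lost.
\end{enumerate}
\end{remark}

Here is the idea of the proof of Theorem~\ref{thord}, say for $\gamma\in\Q$ and a large prime~$p$. If $\nu_p(\gamma^n-1)$ is large, then $\gamma$ is $p$-adically very close to an $n$th root of unity~$\xi$. By the box principle, for a suitable~$c$ and a positive proportion of the exponents~$j$, the number $c\xi^j$ is congruent modulo~$p$ to an integer $\rho_j$ with $0<|\rho_j|\le p/16$. From the $\rho_j$ we build vectors in a space of large dimension~$r$. We attach them to the points $\gamma^s\zeta$ of the affine line, where $\zeta^n=1$, and form an interpolation determinant. The key fact is that this determinant is divisible by high powers of the differences of the points, and that removing these factors divides its degree in the points by about~$r$. The cost of the height of~$\gamma$ then becomes so small that the gain of the constant~$16$ is enough to conclude.

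Several ingredients have antecedents. Interpolation determinants are due to Laurent~\cite{La94}, and the use of all roots of unity at once comes from Bombieri's equivariant Thue--Siegel principle~\cite{Bo93}. Small representatives of a coset, found by the box principle, also appear in the recent work of Pasten \cite[Section~5.2]{Pa26} on the $abc$ conjecture, which builds on a preprint of R.~Zhang. Non-vanishing is obtained from semistability on a ramified cover, as in Faltings and W\"ustholz~\cite{FW94}. The inequality we prove was suggested by the arithmetic Bogomolov inequality and its applications~\cite{Mo94,So94}, although these results are not used. The passage from valuations to large prime factors is Stewart's, in the form given in~\cite{BGH}.

\paragraph{Plan of the article}
The determinant is constructed in Section~\ref{sdet}. We show in Section~\ref{szero} that it does not vanish, and we estimate it at every place in Section~\ref{slocal}. These three sections do not involve~$\gamma$. Theorem~\ref{thord} is proved in Section~\ref{sord}. Section~\ref{scyc} turns it into a lower bound for the product of the primitive divisors, from which Theorems~\ref{thrat}--\ref{thgen} are deduced in Section~\ref{sfinal}.

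\section{Notation and preliminaries}
\label{sprelim}

Let $F$ be a number field. For a place $w$ of~$F$, the absolute value $|\cdot|_w$ extends the usual real or $p$-adic absolute value, and $\epsilon_w=[F_w:\Q_w]/[F:\Q]$. The height of $\alpha\in F$ is $\height(\alpha)=\sum_w\epsilon_w\log^+|\alpha|_w$, where $\log^+=\max\{\log,0\}$. For $\alpha\in K^\times$, the identity $\height(\alpha)=\height(1/\alpha)$ reads
\begin{equation}
\label{eheight}
d\,\height(\alpha)=\sum_{\sigma:K\hookrightarrow\C}\log^+|\sigma(\alpha)^{-1}|+\sum_\gerp\max\{0,\nu_\gerp(\alpha)\}\log\norm\gerp,
\end{equation}
where $\norm\gerp$ is the absolute norm of~$\gerp$. We will need Voutier's bound~\cite{Vo96} in the form of \cite[Lemma~4.2]{BGH}:
\begin{equation}
\label{evout}
\height(\gamma)^{-1}\le4d(\logast d)^3.
\end{equation}

On a space with a chosen basis, $\|\cdot\|_w$ is the maximum norm if $w$ is finite and the Euclidean norm if $w$ is infinite. Symmetric powers carry the monomial basis; tensor products and exterior powers carry the induced bases. By the product formula, a non-zero vector $x$ with coordinates in~$F$ satisfies
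\begin{equation}
\label{eprod}
\sum_w\epsilon_w\log\|x\|_w\ge0.
\end{equation}

The Mahler measure $\mathrm M(P)$ of a complex polynomial $P(y_1,\dots,y_k)$ is the geometric mean of $|P|$ on the torus $|y_1|=\dots=|y_k|=1$. It is multiplicative, and $\mathrm M(y_1-y_2)=1$. If $P$ has degree at most $n_i$ in $y_i$, then its coefficient of $\prod y_i^{j_i}$ has modulus at most $\mathrm M(P)\prod\binom{n_i}{j_i}$, see~\cite{Ma62}. Hence
\begin{equation}
\label{emahler}
|P(y_1,\dots,y_k)|\le \mathrm M(P)\prod_i(1+|y_i|)^{n_i}.
\end{equation}

By \cite[Th\'eor\`eme~11]{Ro83} and \cite[Theorem~15]{RS62},
\begin{equation}
\label{earith}
\omega(n)\le1.4\frac{\log n}{\log\log n},\qquad \ph(n)\ge\frac{n}{2\log\log n}\ge n^{0.97}\qquad(n\ge e^{100}).
\end{equation}
Finally, the Brun--Titchmarsh inequality \cite[Theorem~2]{MV73} says that a reduced class modulo~$n$ contains at most $2X/(\ph(n)\log(X/n))$ primes $p\le X$, if $X>n$. Therefore
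\begin{equation}
\label{ebt}
\sum_{\substack{p\le X\\ p\equiv a\bmod n}}\log p\le\frac{6X}{\ph(n)}\qquad\bigl(X\ge n^{3/2},\ \gcd(a,n)=1\bigr).
\end{equation}

\section{Interpolation determinants}
\label{sdet}

In Sections~\ref{sdet}--\ref{slocal} we fix an integer $r\ge2$, a finite set~$I$, and positive rational \textit{weights} $\delta_a$, for $a\in I$. We put
$$
\mu=\frac1r\sum_{a\in I}\delta_a,
$$
and we assume that $\delta_a\le\mu\le1$ for every~$a$. Let $E$ be an $r$-dimensional space with basis $e_0,\dots,e_{r-1}$, over a field of characteristic~$0$ which will be clear from the context. To each $a\in I$ we attach a vector $v_a\in E$ and a scalar $y_a$, and we write $\bv=(v_a)$ and $\by=(y_a)$. In this section the $y_a$ and the coordinates of the $v_a$ are independent indeterminates.

The construction depends on an integer~$L$, which will tend to infinity. Implied constants may depend on everything except~$L$, and we write
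$$
X\approx Y\quad\text{when}\quad X-Y=O(L^r).
$$
The space $\Sym^LE$ has the basis $e^\lambda=e_0^{\lambda_0}\cdots e_{r-1}^{\lambda_{r-1}}$, where $|\lambda|=\sum\lambda_i=L$. Sums and products over~$\lambda$ always run over these multi-indices. Their number is $R=\binom{L+r-1}{r-1}=O(L^{r-1})$. Put
$$
B=\binom{L+r-1}{r+1}\asymp L^{r+1}.
$$
Comparing coefficients in $(1-x)^{-r-1}$ and $(1-x)^{-r-2}$, we find
\begin{equation}
\label{emom}
\begin{aligned}
\sum_\lambda\lambda_i&=\frac{RL}r,&\qquad L\sum_\lambda\lambda_i&\approx(r+1)B,\\
\sum_\lambda\lambda_i^2&\approx2B,&\qquad \sum_\lambda\lambda_i\lambda_j&=B\quad(i\ne j).
\end{aligned}
\end{equation}

Let $N=\lceil\mu L\rceil$, and let $W$ be a space with basis $f_0,\dots,f_{N-1}$. Set
$$
c_k(y)=\sum_{j=k}^{N-1}\binom jky^{j-k}f_j,\qquad C_k(y)=c_0(y)\wedge\dots\wedge c_{k-1}(y).
$$
We have $c_k(y+\eta)=U_\eta c_k(y)$, where $U_\eta$ is the unipotent map $f_j\mapsto c_j(\eta)$. The coordinate of $C_k(y)$ indexed by $j_1<\dots<j_k$ is an integer multiple of $y^{j_1+\dots+j_k-k(k-1)/2}$. So $C_k(y)$ has degree at most $k(N-k)$ when $k\le N$. Also, since $C_k(0)=f_0\wedge\dots\wedge f_{k-1}$, the product $C_k(0)\wedge C_{k'}(y)$ is divisible by $y^{kk'}$. After a translation this becomes
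\begin{equation}
\label{evdm}
(y-y')^{kk'}\ \text{ divides }\ C_k(y)\wedge C_{k'}(y').
\end{equation}

For $a\in I$ and $k\ge0$ put $i_a(k)=\lceil(k+1)/\delta_a\rceil$. The \textit{rows} belonging to~$a$ are the vectors
$$
v_a^{i_a(k)}e^\kappa\otimes c_k(y_a)\in\Sym^LE\otimes W\qquad\bigl(i_a(k)\le L,\quad|\kappa|=L-i_a(k)\bigr).
$$
Let $\Omega_a(v_a,y_a)$ be their exterior product, taken in some fixed order. An integer~$l$ satisfies $l\ge i_a(k)$ if and only if $k<\lfloor\delta_al\rfloor$. Hence, in the special case $v_a=e_j$, the rows are
\begin{equation}
\label{especial}
e^\lambda\otimes c_k(y_a)\qquad\bigl(|\lambda|=L,\quad0\le k<\lfloor\delta_a\lambda_j\rfloor\bigr).
\end{equation}
In particular, the total number of rows is $M=\sum_a\sum_\lambda\lfloor\delta_a\lambda_0\rfloor$, and
\begin{equation}
\label{ecorank}
0\le NR-M=O(L^{r-1}).
\end{equation}
So the matrix formed by all the rows is almost square. Its maximal minors are the coordinates of $\Omega=\bigwedge_a\Omega_a$.

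The group $\GL(E)$ acts on all these spaces, trivially on~$W$. The determinant of~$g$ on $\Sym^lE$ is $\det g$ raised to the power $\sum_{|\kappa|=l}\kappa_1$. Applying this with $l=L-i_a(k)$ for each~$k$, we get
\begin{equation}
\label{ecov}
\Omega_a(gv_a,y_a)=(\det g)^{-t_a}\,g\,\Omega_a(v_a,y_a),\qquad t_a=\sum_\lambda\lambda_1\lfloor\delta_a\lambda_0\rfloor\approx B\delta_a.
\end{equation}

For distinct $a,b\in I$ put
$$
m_{ab}=\sum_\lambda\lfloor\delta_a\lambda_0\rfloor\lfloor\delta_b\lambda_1\rfloor\approx B\delta_a\delta_b .
$$
For a subset $I'\subset I$ define, up to sign,
$$
G_{I'}=\prod_{\{a,b\}\subset I'}(y_a-y_b)^{-m_{ab}}\bigwedge_{a\in I'}\Omega_a,
$$
where the product runs over the two-element subsets. We write $G=G_I$.

\begin{proposition}
\label{pdeg}
The coordinates of each $G_{I'}$ belong to $\Z[\bv,\by]$. The vector $G$ is homogeneous in $v_a$ of degree $B\delta_a+O(L^r)$, and its degree in $y_a$ is at most $B\delta_a(\mu-\delta_a)+O(L^r)$.
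\end{proposition}

\begin{proof}
Let $a\ne b$. Over the field $\Q(\bv)$ there is $g\in\GL(E)$ with $ge_0=v_a$ and $ge_1=v_b$. By~\eqref{ecov}, the power of $y_a-y_b$ dividing $\Omega_a\wedge\Omega_b$ may therefore be computed with $v_a=e_0$ and $v_b=e_1$. Now group the rows~\eqref{especial} according to~$\lambda$, and apply~\eqref{evdm} to each group. We find that $(y_a-y_b)^{m_{ab}}$ divides $\Omega_a\wedge\Omega_b$ in $\Q(\bv)[\by]$. By Gauss' lemma it does so in $\Z[\bv,\by]$. The polynomials $y_a-y_b$ are pairwise coprime, so the first assertion follows.

The degree of $\Omega_a$ in $v_a$ is
$$
\sum_\lambda\ \sum_{k<\lfloor\delta_a\lambda_0\rfloor}i_a(k)\approx\frac{\delta_a}2\sum_\lambda\lambda_0^2\approx B\delta_a .
$$
Its degree in $y_a$ may be computed with $v_a=e_0$. Since $\delta_aL\le N$, it is at most
$$
\sum_\lambda\lfloor\delta_a\lambda_0\rfloor\bigl(N-\lfloor\delta_a\lambda_0\rfloor\bigr)\approx B\delta_a\bigl((r+1)\mu-2\delta_a\bigr).
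$$
The division lowers this degree by $\sum_{b\ne a}m_{ab}\approx B\delta_a(r\mu-\delta_a)$.
\end{proof}

\section{A zero estimate}
\label{szero}

Call a family $\bv$ of vectors in $\C^r$ \textit{balanced} if
$$
\sum_{v_a\in U}\delta_a\le\mu\dim U
$$
for every subspace $U\subset\C^r$. Taking $U=0$, we see that the vectors of a balanced family are non-zero.

Recall that the slope of a vector bundle on a smooth complex projective curve is its degree divided by its rank. The bundle is \textit{semistable} if no subbundle has a larger slope. We use two standard facts, see \cite[Section~6.4]{La04}.
\begin{itemize}
\item
Among the subbundles of maximal slope there is one containing all the others.
\item
If $\calE$ is semistable, then so is $\Sym^L\calE$, and its slope is $L$ times that of~$\calE$ \cite[Corollary~6.4.14]{La04}.
\end{itemize}

\begin{proposition}
\label{pzero}
If $\bv$ is balanced and the $y_a\in\C$ are distinct, then $G(\bv,\by)\ne0$ for all large~$L$.
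\end{proposition}

\begin{proof}
Let $q$ be a common denominator of the weights, and let $X$ be the smooth projective model of the curve $z^q=\prod_a(y-y_a)$. The map $f:X\to\PP^1$ given by~$y$ is a cyclic cover of degree~$q$. There is a single point $x_a$ above $y_a$, and $z$ is a local parameter at~$x_a$. Let $\calE\supset\calO_X^r$ be the vector bundle obtained by adjoining, near each $x_a$, the local section $z^{-q\delta_a}v_a$. Its degree is $q\sum\delta_a$, so its slope is $q\mu$.

We claim that $\calE$ is semistable. Let $\calE'$ be the largest subbundle of maximal slope, and let $r'$ be its rank. It is invariant under the Galois group of~$f$, so its generic fibre comes from a subspace of $\C(y)^r$. This subspace defines a subbundle $E'$ of $\calO_{\PP^1}^r$, and $\calE'\cap\calO_X^r=f^*E'$. Write
$$
E'\cong\calO(-l_1)\oplus\dots\oplus\calO(-l_{r'}),\qquad l_i\ge0,\qquad l=l_1+\dots+l_{r'}.
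$$
The $i$th summand is generically spanned by a vector of polynomials of degree at most~$l_i$. The coefficients of these $r'$ vectors span a subspace $U\subset\C^r$ with $\dim U\le r'+l$, and every local section of $\calE'$ takes its values in~$U$.

The quotient $\calE'/f^*E'$ embeds in $\calE/\calO_X^r$. It is therefore supported on the points $x_a$, and has length at most $q\delta_a$ at~$x_a$. If this length is positive, then $\calE'$ has a local section with a pole at~$x_a$. The leading coefficient of such a section is a non-zero multiple of~$v_a$, so that $v_a\in U$. Since $\bv$ is balanced and $\mu\le1$, we conclude that
$$
\deg\calE'\le-ql+q\sum_{v_a\in U}\delta_a\le-ql+q\mu(r'+l)\le q\mu r'.
$$
This proves the claim. Hence $\Sym^L\calE$ is semistable of slope $q\mu L$.

Suppose now that $G(\bv,\by)=0$. Then the rows are linearly dependent:
$$
\sum_{a,k}u_{a,k}\otimes c_k(y_a)=0,\qquad u_{a,k}\in v_a^{i_a(k)}\Sym^{L-i_a(k)}E,
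$$
where the $u_{a,k}$ are not all zero. Consider the rational function
$$
\phi(y)=\sum_{a,k}\frac{u_{a,k}}{(y-y_a)^{k+1}}.
$$
It is non-zero because the $y_a$ are distinct. As $k+1\le\delta_ai_a(k)$, it defines a global section of $\Sym^L\calE$. At infinity we have the expansion
$$
(y-y_a)^{-k-1}=\sum_{j\ge k}\binom jky_a^{j-k}y^{-j-1},
$$
so the linear relation says that $\phi(y)=O(y^{-N-1})$. Thus our section vanishes on a divisor of degree $q(N+1)$. It generates a line subbundle of degree at least $q(N+1)>q\mu L$, which contradicts semistability.
\end{proof}

\section{Local estimates}
\label{slocal}

Let $w$ be a place of a number field~$F$. For non-zero vectors $v_a\in F_w^r$ and scalars $y_a\in F_w$, define
$$
\Lambda_w(\bv,\by)=\limsup_{L\to\infty}\frac1B\log\|G(\bv,\by)\|_w .
$$
In the proofs we omit the subscript~$w$ from norms and absolute values.

\begin{lemma}
\label{ltop}
For each $L$, let $\psi$ be an automorphism of $\Sym^LE\otimes W$ over $F_w$ such that $\psi$ and $\psi^{-1}$ have operator norms $e^{O(L)}$. Then, for non-zero $x\in\bigwedge^M(\Sym^LE\otimes W)$,
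$$
\log\|\psi x\|_w\approx\log\|x\|_w+\log|\det\psi|_w .
$$
\end{lemma}

\begin{proof}
By the singular value decomposition, or by the Smith normal form, we may assume that $\psi$ is diagonal, with entries of size $e^{O(L)}$. On the $M$th exterior power each diagonal entry is $\det\psi$ divided by $NR-M$ of these entries. It remains to use~\eqref{ecorank}.
\end{proof}

\begin{proposition}
\label{plocal}
\begin{enumerate}
\item
\label{icov}
For $g\in\GL_r(F_w)$ we have
$$
\Lambda_w(g\bv,\by)=\Lambda_w(\bv,\by)+\mu\log|\det g|_w .
$$

\item
\label{ifin}
If $w$ is finite, then
$$
\Lambda_w(\bv,\by)\le\sum_a\delta_a\bigl(\log\|v_a\|_w+\mu\log^+|y_a|_w\bigr).
$$

\item
\label{iinf}
If $w$ is infinite, then
$$
\Lambda_w(\bv,\by)\le\sum_a\delta_a\bigl(\log\|v_a\|_w+\mu\log^+|y_a|_w+\mu+\mu\log(r+1)\bigr).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
The determinant of $g$ on $\Sym^LE\otimes W$ is $(\det g)^{NRL/r}$. We have $NRL/r\approx(r+1)\mu B$ and $\sum t_a\approx r\mu B$. So item~\ref{icov} follows from~\eqref{ecov} and Lemma~\ref{ltop}. Item~\ref{ifin} is immediate from Proposition~\ref{pdeg}.

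For item~\ref{iinf} we work over~$\C$. By homogeneity we may assume that $\|v_a\|=1$ for all~$a$. We first bound $\Omega$ when $|y_a|=1$ for all~$a$.

Put $b_\lambda=b\,(\lambda_0!\cdots\lambda_{r-1}!)^{1/2}$, where $b>0$ is chosen so that $\prod_\lambda b_\lambda=1$. Since $r^{-L}L!\le\prod\lambda_i!\le L!$, we have $\log b_\lambda=O(L)$. Let $\psi$ multiply $e^\lambda\otimes f_j$ by $b_\lambda$. The Hermitian norm $x\mapsto\|\psi x\|$ is invariant under the unitary group of~$E$: on $\Sym^LE$ it is a multiple of the norm induced from $E^{\otimes L}$. Lemma~\ref{ltop} and Hadamard's inequality for blocks give
$$
\log\|\Omega\|\le\sum_a\log\|\psi\Omega_a\|+O(L^r).
$$
By unitary invariance and~\eqref{ecov}, we may compute $\|\psi\Omega_a\|$ with $v_a=e_0$. Writing $k_\lambda=\lfloor\delta_a\lambda_0\rfloor$, we obtain from~\eqref{especial}
$$
\log\|\psi\Omega_a\|=\sum_\lambda k_\lambda\log b_\lambda+\sum_\lambda\log\|C_{k_\lambda}(y_a)\| .
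$$
By symmetry, $\sum_\lambda\lambda_0\log b_\lambda=(L/r)\sum_\lambda\log b_\lambda=0$. So the first sum is $O(L^r)$. For the second sum we use
$$
\|c_k(y_a)\|\le\sum_{j<N}\binom jk=\binom N{k+1}\le(r+1)^{k+1}e^{N/(r+1)}.
$$
Together with~\eqref{emom}, this bounds the second sum by
$$
\sum_\lambda\left(\binom{k_\lambda+1}2\log(r+1)+\frac{k_\lambda N}{r+1}\right)\approx B\delta_a\bigl(\delta_a\log(r+1)+\mu\bigr).
$$
Hence, uniformly on the torus $|y_a|=1$,
\begin{equation}
\label{etorus}
\log\|\Omega\|\le B\sum_a\delta_a\bigl(\delta_a\log(r+1)+\mu\bigr)+O(L^r).
\end{equation}

Now regard the coordinates of~$G$ as polynomials in~$\by$. Each has the same Mahler measure as the corresponding coordinate of~$\Omega$, so the logarithm of this measure is bounded by the right-hand side of~\eqref{etorus}. The number of coordinates is $\binom{NR}{M}=\exp O(L^{r-1}\log L)$, by~\eqref{ecorank}. Using~\eqref{emahler} and Proposition~\ref{pdeg}, we get, for arbitrary~$\by$,
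$$
\Lambda_w(\bv,\by)\le\sum_a\delta_a\bigl(\delta_a\log(r+1)+\mu+(\mu-\delta_a)\log(1+|y_a|)\bigr).
$$
Item~\ref{iinf} follows, since $\log(1+|y_a|)\le\log(r+1)+\log^+|y_a|$.
\end{proof}

The next proposition gives a gain at a finite place where the points gather in clusters and the vectors of each cluster are nearly proportional.

\begin{proposition}
\label{pcluster}
Let $S$ and $V$ be positive integers with $S\le r$. Let $w$ be finite, and let $\varpi\in F_w$ satisfy $0<|\varpi|_w<1$. Suppose that $I$ is partitioned into sets $\{a_0,\dots,a_{S-1}\}$, called clusters, and that in each cluster
\begin{equation}
\label{ecluster}
\delta_{a_s}=\frac{S-s}V,\qquad y_{a_s}=\eta+\varpi^Vu_s,\qquad v_{a_s}=\sum_{i=0}^{S-1}x_{si}\varpi^iz_i\qquad(0\le s<S).
\end{equation}
Here the scalars $\eta,u_s,x_{si}$ and the vectors $z_i$ are $w$-integral, and may depend on the cluster. Then
$$
\Lambda_w(\bv,\by)\le\frac{S-1}3\,r\mu\log|\varpi|_w .
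$$
\end{proposition}

\begin{proof}
We regard $\varpi$, all the $\eta,u_s,x_{si}$, and all coordinates of the $z_i$ as independent indeterminates, and we substitute~\eqref{ecluster} into~$G$. The coordinates of~$G$ become polynomials with integer coefficients. It suffices to show that they are divisible by $\varpi$ to the power $B(S-1)r\mu/3-O(L^r)$.

The vector $G$ is the exterior product of the $G_{I'}$, taken over the clusters~$I'$, divided by powers of differences $y_a-y_b$ with $a,b$ in distinct clusters. These differences are coprime to~$\varpi$. Put
$$
\delta_s=\frac{S-s}V,\qquad\Delta_1=\sum_{s<S}\delta_s=\frac{S(S+1)}{2V},\qquad\Delta_2=\sum_{s<S}\delta_s^2 .
$$
There are $r\mu/\Delta_1$ clusters, and $\sum s\delta_s=(S-1)\Delta_1/3$. So it is enough to prove, for one cluster~$I'$, that
\begin{equation}
\label{eone}
\operatorname{ord}_\varpi G_{I'}\ge B\sum_{s<S}s\delta_s-O(L^r).
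\end{equation}

The order in~$\varpi$ is not changed by invertible linear maps defined over the field generated by the other indeterminates. Using~\eqref{ecov} and the map~$U_\eta$, we may thus assume that $z_i=e_i$ and $\eta=0$. Then $v_{a_s}=gv'_s$, where
$$
v_s'=\sum_{i<S}x_{si}e_i,\qquad g=\operatorname{diag}(1,\varpi,\dots,\varpi^{S-1},1,\dots,1).
$$
Note also that $c_k(\varpi^Vu)$ is obtained from $\varpi^{-Vk}c_k(u)$ by multiplying each $f_j$ by $\varpi^{Vj}$. Hence~\eqref{ecov} gives
$$
\bigwedge_s\Omega_{a_s}(v_{a_s},y_{a_s})=\varpi^{-\Theta}\,\Pi\,\Omega',\qquad\Omega'=\bigwedge_s\Omega_{a_s}(v'_s,u_s).
$$
Here $\Omega'$ does not involve~$\varpi$, the map $\Pi$ multiplies $e^\lambda\otimes f_j$ by $\varpi$ to the power $\sum_{i<S}i\lambda_i+Vj$, and
\begin{equation}
\label{etheta}
\Theta=\binom S2\sum_st_{a_s}+V\sum_s\sum_\lambda\binom{\lfloor\delta_s\lambda_0\rfloor}2\approx B\left(\binom S2\Delta_1+V\Delta_2\right).
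\end{equation}

Put $\sigma(\lambda)=\sum_{i<S}\lambda_i$ and $\beta(\lambda)=\sum_{i<S}\delta_i\lambda_i$. Our choice of the weights gives
$$
\sum_{i<S}i\lambda_i+Vj=S\sigma(\lambda)+V\bigl(j-\beta(\lambda)\bigr).
$$
Consider a non-zero coordinate of~$\Omega'$. It is indexed by a set $\Xi$ of pairs $(\lambda,j)$. Each row of $\Omega'$ is homogeneous for the grading~$\sigma$, of the same degree as it would be with $e_0$ in place of $v'_s$. Therefore
$$
\sum_{(\lambda,j)\in\Xi}\sigma(\lambda)=\sum_s\sum_\lambda\sigma(\lambda)\lfloor\delta_s\lambda_0\rfloor\approx B(S+1)\Delta_1 .
$$
For a given $\lambda$, the $j$ that occur in $\Xi$ are distinct non-negative integers. Therefore
$$
\sum_{(\lambda,j)\in\Xi}\bigl(j-\beta(\lambda)\bigr)\ge-\frac12\sum_\lambda\bigl(\beta(\lambda)+1\bigr)^2\approx-\frac B2(\Delta_1^2+\Delta_2).
$$
We have proved that
\begin{equation}
\label{epi}
\operatorname{ord}_\varpi\Pi\,\Omega'\ge B\left(S(S+1)\Delta_1-\frac V2(\Delta_1^2+\Delta_2)\right)-O(L^r).
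\end{equation}
Finally, the denominator in the definition of $G_{I'}$ has order
\begin{equation}
\label{eden}
V\sum_{s<s'}m_{a_sa_{s'}}\approx\frac{BV}2(\Delta_1^2-\Delta_2).
\end{equation}
Subtract~\eqref{etheta} and~\eqref{eden} from~\eqref{epi}. As $V\Delta_1=S(S+1)/2$, the resulting coefficient of~$B$ is
$$
S(S+1)\Delta_1-V\Delta_1^2-\binom S2\Delta_1-V\Delta_2=S\Delta_1-V\Delta_2=\sum_{s<S}s\delta_s .
$$
This is~\eqref{eone}.
\end{proof}

\section{Proof of Theorem~\ref{thord}}
\label{sord}

Put $A=16^d|D_K|^{1/2}$. We begin with the small representatives.

\begin{lemma}
\label{lbox}
Let $\gerq$ be an ideal of $\calO_K$ with $\norm\gerq\ge2A$, such that $\gamma$ is a unit at every prime dividing~$\gerq$. Put $H=(\norm\gerq)^{1/d}/16$. For every $n\ge1$ there exist $c\in\calO_K$, a set $J\subset\{0,\dots,n-1\}$ with $\#J\ge n/A$, and non-zero $\rho_j\in\calO_K$ for $j\in J$, such that
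$$
\rho_j\equiv c\gamma^j\bmod\gerq,\qquad|\sigma(\rho_j)|\le H\quad\text{for all }\sigma:K\hookrightarrow\C .
$$
\end{lemma}

\begin{proof}
Let $K$ have $r_2$ complex places. In $K\otimes\mathbb R$, the lattice $\calO_K$ has covolume $2^{-r_2}|D_K|^{1/2}$. The set where all conjugates have modulus at most $H/2$ has volume $(\pi/4)^{r_2}H^d$. By averaging, some translate of this set contains $k$ lattice points, where
$$
k\ge H^d|D_K|^{-1/2}=\norm\gerq/A\ge2 .
$$
These points have at least $2k-2\ge k$ distinct non-zero differences. Hence the set $\mathcal A$ of non-zero integers of~$K$ with all conjugates bounded by~$H$ has at least $\norm\gerq/A$ elements. They are pairwise incongruent modulo~$\gerq$, because $(2H)^d<\norm\gerq$.

Send each pair $(j,\rho)\in\{0,\dots,n-1\}\times\mathcal A$ to the class of $\rho\gamma^{-j}$ modulo~$\gerq$. Some class $c$ is attained by at least $n/A$ pairs, and these pairs have distinct first coordinates.
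\end{proof}

Write $\height=\height(\gamma)$ and $\nu=\nu_\gerp(\gamma^n-1)$, and let $\ell$ be the least integer with $2^\ell\ge2A$. We are going to prove that
\begin{equation}
\label{egoal}
\nu\le26\,\ell A(\height+1)\logast n .
\end{equation}
This implies the theorem. Indeed, $\ell\le7d\logast|D_K|$, and $\height+1\le5d(\logast d)^3\height$ by~\eqref{evout}. Moreover $d^2(\logast d)^3\le4^{d-1}$ for all $d\ge1$, and $26\cdot7\cdot5/4<250$.

If $n\le2A$, then~\eqref{egoal} follows from the inequality $\nu\log2\le d(n\height+\log2)$, which is a consequence of~\eqref{eheight}. So let $n>2A$; in particular, $n\ge33$. Put
$$
V=\left\lfloor\frac{\nu-\nu_\gerp(n)}\ell\right\rfloor .
$$
Since $\nu_\gerp(n)\le1.5\,d\log n$ and $\ell>4d$, it suffices to show that
\begin{equation}
\label{egoalv}
V\le25A(\height+1)\log n .
\end{equation}
We may assume that $V\ge1$. Then $\gamma$ is a $\gerp$-adic unit.

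\paragraph{The configuration}
Apply Lemma~\ref{lbox} with $\gerq=\gerp^\ell$, and put $m=\#J$. Then $3\le m\le n$ and $m\ge n/A$. Set
$$
\tau=\lceil2\log n\rceil,\qquad T=\tau+1,\qquad S=3\tau+1,\qquad r=mT .
$$
Note that $\tau\ge7$, that $S\le r$, and that $2T\le S+1\le3T$.

Let $F\subset\C$ be the field generated by $K$ and the $n$th roots of unity. We take
$$
E=\bigoplus_{j\in J}F[z]/(z^T),
$$
with the basis formed by $1,z,\dots,z^{T-1}$ in each summand. The set $I$ consists of the pairs $a=(s,\zeta)$ with $0\le s<S$ and $\zeta^n=1$, and
$$
\delta_a=\frac{S-s}V,\qquad y_a=\gamma^s\zeta,\qquad v_a=\bigl(\zeta^j(\rho_j+z)^s\bigr)_{j\in J}.
$$
The $y_a$ are distinct, because $\gamma$ is not a root of unity. With $\Delta_1=S(S+1)/2V$ we have
\begin{equation}
\label{emu}
\mu=\frac{n\Delta_1}{mT},\qquad\sum_a\delta_a=r\mu,\qquad\sum_{a=(s,\zeta)}s\delta_a=\tau r\mu .
\end{equation}
Also $\delta_a\le S/V\le\Delta_1/T\le\mu$. We will show that
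\begin{equation}
\label{emulow}
\mu(\height+1)\ge0.44 .
\end{equation}
Since $\mu\le3AS/2V$ and $S\le7.2\log n$, this gives~\eqref{egoalv}. In proving~\eqref{emulow} we may assume that $\mu\le1$, so that Sections~\ref{sdet}--\ref{slocal} apply.

\paragraph{The family $\bv$ is balanced}
For a subspace $U$ of $E\otimes_F\C$ put
$$
\chi(U)=\sum_{v_a\in U}\delta_a-\mu\dim U .
$$
We have $\chi(U+U')+\chi(U\cap U')\ge\chi(U)+\chi(U')$. Hence there is a largest subspace~$U$ at which $\chi$ attains its maximum.

Let an $n$th root of unity $\zeta$ act on the $j$th summand of~$E$ as multiplication by~$\zeta^j$. This action permutes the $v_a$ and preserves their weights, so $U$ is invariant. The summands carry distinct characters. Thus $U=\bigoplus U_j$, with $U_j$ contained in the $j$th summand.

Suppose that there are exactly $k$ values of~$s$ for which $U$ contains some $v_{(s,\zeta)}$. Each $U_j$ contains the corresponding $k$ powers $(\rho_j+z)^s$. Any $T$ or fewer of these powers are linearly independent modulo~$z^T$, since a non-zero polynomial with at most $T$ terms cannot vanish to order~$T$ at $\rho_j\ne0$. Hence $\dim U\ge m\min\{k,T\}$, and
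$$
\sum_{v_a\in U}\delta_a\le n\min\left\{\frac{kS}V,\Delta_1\right\}\le\frac{n\Delta_1}T\min\{k,T\}\le\mu\dim U .
$$
So the maximum of $\chi$ is not positive, as required.

By Proposition~\ref{pzero}, $G(\bv,\by)\ne0$ for all large~$L$. Let $\Sigma$ be the finite set of places of~$F$ that are infinite, or lie above~$\gerp$, or satisfy $|\gamma|_w>1$. Outside $\Sigma$ all the $v_a$ and $y_a$ are integral, so $\|G(\bv,\by)\|_w\le1$. We divide~\eqref{eprod} by~$B$ and let $L\to\infty$, obtaining
\begin{equation}
\label{eglobal}
\sum_{w\in\Sigma}\epsilon_w\Lambda_w(\bv,\by)\ge0 .
\end{equation}

We now bound each term. For a scalar $\theta\ne0$, let $g_\theta$ be the automorphism of~$E$ induced by $z\mapsto\theta z$. Its determinant is $\theta^{r\tau/2}$.

\paragraph{Infinite places}
For $a=(s,\zeta)$ we have $\|g_Hv_a\|_w\le m^{1/2}(2H)^s$. Items~\ref{icov} and~\ref{iinf} of Proposition~\ref{plocal}, together with~\eqref{emu}, give
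\begin{equation}
\label{earch}
\frac{\Lambda_w(\bv,\by)}{r\mu}\le\frac12\log m+\tau\log(2H)-\frac\tau2\log H+\mu\bigl(\tau\log^+|\gamma|_w+1+\log(r+1)\bigr).
\end{equation}

\paragraph{Finite places not above $\gerp$}
The $v_a$ are integral, so item~\ref{ifin} of Proposition~\ref{plocal} gives
\begin{equation}
\label{eother}
\frac{\Lambda_w(\bv,\by)}{r\mu}\le\mu\tau\log^+|\gamma|_w .
\end{equation}

\paragraph{Places above $\gerp$}
Choose $\varpi\in K$ with $\nu_\gerp(\varpi)=\ell$, and let $\xi$ be an $n$th root of unity that is $w$-adically nearest to~$\gamma$. Every other $n$th root of unity satisfies $|\gamma-\zeta|_w\ge|\xi-\zeta|_w$. Hence $|\gamma^n-1|_w\ge|\gamma-\xi|_w|n|_w$, and by the definition of~$V$,
$$
|\gamma-\xi|_w\le|\varpi|_w^V .
$$
Partition $I$ into the clusters $\{(s,\eta\xi^{-s}):0\le s<S\}$, one for each $n$th root of unity~$\eta$. For $a=(s,\eta\xi^{-s})$ we have
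$$
y_a=\eta(\gamma/\xi)^s\equiv\eta\bmod\varpi^V .
$$
Next, $\rho_j\equiv c\gamma^j\equiv c\xi^j\bmod\varpi$. So $\xi^{-j}(\rho_j+\varpi z)=c+\varpi p_j(z)$, where the polynomial $p_j$ has $w$-integral coefficients. It follows that
$$
g_\varpi v_a=\bigl(\eta^j(c+\varpi p_j)^s\bigr)_{j\in J}=\sum_{i=0}^s\binom sic^{s-i}\varpi^iz_i,\qquad z_i=\bigl(\eta^jp_j^i\bigr)_{j\in J}.
$$
Thus Proposition~\ref{pcluster} applies to $(g_\varpi\bv,\by)$, with $(S-1)/3=\tau$. Combining it with item~\ref{icov} of Proposition~\ref{plocal}, we obtain
\begin{equation}
\label{eatp}
\frac{\Lambda_w(\bv,\by)}{r\mu}\le\tau\log|\varpi|_w-\frac\tau2\log|\varpi|_w=\frac\tau2\log|\varpi|_w .
\end{equation}

\paragraph{Conclusion}
We have
$$
\sum_{w\mid\gerp}\epsilon_w\log|\varpi|_w=-\frac1d\log\norm\gerq=-\log(16H).
$$
When we insert~\eqref{earch}--\eqref{eatp} into~\eqref{eglobal}, the terms in $\log H$ cancel, and we are left with
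\begin{equation}
\label{ekey}
\tau\log2\le\frac12\log m+\mu\bigl(\tau\height+1+\log(r+1)\bigr).
\end{equation}
Here $\log m\le\log n\le\tau/2$. Since $\tau\ge7$, we also have
$$
1+\log(r+1)\le1+\log n+\log(\tau+2)\le\tau .
$$
Therefore $\mu(\height+1)\ge\log2-1/4>0.44$. This proves~\eqref{emulow}, and with it Theorem~\ref{thord}. \qed

\section{Cyclotomic polynomials and primitive divisors}
\label{scyc}

Let $\Phi_n$ be the $n$th cyclotomic polynomial. The following facts are Propositions~8.1 and~8.2 of~\cite{BGH}; they rest on the work of Schinzel~\cite{Sc74} and of Bilu and Luca~\cite{BL21}.

\begin{proposition}
\label{pcyc}
\begin{enumerate}
\item
We have $|\height(\Phi_n(\gamma))-\ph(n)\height(\gamma)|\le2^{\omega(n)}\log(\pi n)$.

\item
For every complex embedding $\sigma$ of~$K$,
$$
\log|\Phi_n(\sigma(\gamma))|\ge-10^{14}d^5\height(\gamma)2^{\omega(n)}\logast n .
$$

\item
If $n\ge2^{d+1}$ and $\gerp$ is not a primitive divisor of $\gamma^n-1$, then $\nu_\gerp(\Phi_n(\gamma))\le\nu_\gerp(n)$.
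\end{enumerate}
\end{proposition}

Directly from the definition, a primitive divisor $\gerp$ of $\gamma^n-1$ satisfies
$$
\nu_\gerp(\Phi_n(\gamma))=\nu_\gerp(\gamma^n-1),\qquad\norm\gerp\equiv1\bmod n .
$$
Let $\calP$ be the set of rational primes lying below the primitive divisors of $\gamma^n-1$. None of them divides~$n$.

\begin{corollary}
\label{crad}
If $n\ge e^{100d}$, then
$$
\sum_{p\in\calP}\log p\ge\frac{\ph(n)}{2C_K\log n}.
$$
\end{corollary}

\begin{proof}
Apply~\eqref{eheight} to $\alpha=\Phi_n(\gamma)$. The non-primitive primes contribute at most $d\log n$. Proposition~\ref{pcyc} and~\eqref{evout} give
\begin{align*}
\frac1d\sum_{\gerp\text{ primitive}}&\nu_\gerp(\gamma^n-1)\log\norm\gerp\\
&\ge\ph(n)\height(\gamma)-2^{\omega(n)}\log(\pi n)-10^{14}d^5\height(\gamma)2^{\omega(n)}\log n-\log n\\
&\ge\bigl(\ph(n)-2\cdot10^{14}d^52^{\omega(n)}\log n\bigr)\height(\gamma).
\end{align*}
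For $n\ge e^{100d}$ we have
$$
4\cdot10^{14}\le n^{0.34},\qquad d^5\le n^{0.05},\qquad2^{\omega(n)}\le n^{0.22},\qquad\log n\le n^{0.05}.
$$
As $\ph(n)\ge n^{0.97}$, the left-hand side is at least $\ph(n)\height(\gamma)/2$. On the other hand, $\sum_{\gerp\mid p}\log\norm\gerp\le d\log p$. So, by Theorem~\ref{thord}, the left-hand side is at most $C_K\height(\gamma)\log n\sum_{p\in\calP}\log p$.
\end{proof}

\section{Proofs of Theorems~\ref{thrat}, \ref{thquad} and~\ref{thgen}}
\label{sfinal}

In all three theorems $n\ge e^{100d}|D_K|^{10}$. Hence $C_K\le e^{10d}|D_K|\le n^{0.1}$, and~\eqref{earith} gives
\begin{equation}
\label{ebig}
\frac{\ph(n)^2}{24C_K\log n}\ge n^{1.75}.
\end{equation}
By Corollary~\ref{crad} the set $\calP$ is not empty. Let $P$ be its largest element. If $\calP$ is contained in $k$ residue classes modulo~$n$, then Corollary~\ref{crad} and~\eqref{ebt} show that
\begin{equation}
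\label{eclasses}
\max\{P,n^{3/2}\}\ge\frac{\ph(n)^2}{12kC_K\log n}.
\end{equation}
In each case below the right-hand side exceeds $n^{3/2}$, by~\eqref{ebig}, and is therefore a lower bound for~$P$.

\begin{proof}[Proof of Theorem~\ref{thrat}]
Every $p\in\calP$ is congruent to $1$ modulo~$n$, and $C_\Q=16000$. Apply~\eqref{eclasses} with $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thquad}]
Let $\gerp$ be a primitive divisor above~$p$. If $\norm\gerp=p$, then $p\equiv1\bmod n$. Otherwise $p$ is inert, and $\gamma^{p+1}$ is congruent modulo~$\gerp$ to the norm of~$\gamma$. If this norm is~$1$, then $p\equiv-1\bmod n$. If it is $-1$, then $n$ divides $2(p+1)$ but not $p+1$; note that $p$ is odd, as $p^2>n$. In that case $n$ is even and $p\equiv n/2-1\bmod n$.

So~\eqref{eclasses} holds with $k=2$. It remains to observe that $24C_K\le3\cdot10^7|D_K|^{1/2}\log|D_K|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thgen}]
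Every $p\in\calP$ satisfies $p^f\equiv1\bmod n$ for some $f\le d$. The congruence $x^f\equiv1\bmod n$ has at most $2f^{\omega(n)}$ solutions. Hence $\calP$ lies in $k=2d^{\omega(n)+1}$ classes. Since $\log\log n\ge10\log d$, we have $d^{\omega(n)+1}\le n^{0.15}$ by~\eqref{earith}. Now~\eqref{eclasses} yields~\eqref{eunder}.

To prove~\eqref{enorm}, let $X$ be the maximum of $n^{3/2}$ and the norms of the primitive divisors. We may assume that $X<n^2$. If $p$ lies below a primitive divisor of residue degree at least~$2$, then $p\le X^{1/2}<n$. There is at most one such prime in each of our $k$ classes, so the sum of their logarithms is at most
$$
2n^{0.15}\log n\le\frac{\ph(n)}{4C_K\log n}.
$$
The remaining primes in $\calP$ satisfy $p\le X$ and $p\equiv1\bmod n$. Corollary~\ref{crad} and~\eqref{ebt} therefore give
$$
\frac{6X}{\ph(n)}\ge\frac{\ph(n)}{4C_K\log n}.
$$
By~\eqref{ebig} this forces $X>n^{3/2}$. So $X$ is the norm of a primitive divisor, and~\eqref{enorm} follows.
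\end{proof}

\begin{remark}
\label{rlog}
The factor $\log n$ that separates Theorem~\ref{thrat} from Stewart's conjecture comes from~\eqref{ekey}. The term $\frac12\log m$ there reflects the Euclidean length of a vector with $m\asymp n$ coordinates of equal size. To overcome it we need $\tau\gg\log n$, and the bound for~$V$ is proportional to~$\tau$. For fixed~$\gamma$, a bounded choice of~$\tau$ would show that $\nu_p(\gamma^{p-1}-1)$ is bounded, which is the hypothesis of Murty and S\'eguin. We have not been able to prove this.
\end{remark}

\end{document}
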